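\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\Pp}{{\mathcal P}}
\newcommand{\D}{{\mathcal D}}
\def\im{{\rm i}}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}

\begin{document}
\title[Semirelativistic NLS and half wave in the energy space]
{Radial semirelativistic NLS and half wave in the energy space:
well-posedness and finite time blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the half wave equation (HW) and the semirelativistic NLS (sNLS)
are locally well-posed in the energy space $H^{1/2}_{rad}(\R^n)$, $n\geq 2$,
for every energy subcritical power $1<p<1+\frac2{n-1}$. Uniqueness is
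unconditional, and solutions exist and keep their $H^1$ regularity as long as
the $H^{1/2}$ norm is bounded. In the focusing case, with $p\geq 1+\frac2n$,
we prove that every radial solution of negative energy blows up in finite
time. This includes the $L^2$ critical power. As consequences we obtain the
orbital stability of the small $L^2$ supercritical ground states of sNLS
under radial perturbations, and a sharp dichotomy between global existence
and blow-up for HW.
\end{abstract}

\maketitle

This paper deals with radial solutions of
\begin{equation}\label{eq}
\begin{cases}
\im\partial_t u=Au-\mu|u|^{p-1}u,\quad (t,x)\in\R\times\R^n,\\
u(0,x)=f(x),
\end{cases}
\end{equation}
where $n\geq2$ and $A=\sqrt{m^2-\Delta}$. The choice $m=0$ gives the half wave
equation (HW), and $m=1$ gives the semirelativistic NLS (sNLS). The equation
is focusing for $\mu=1$ and defocusing for $\mu=-1$. We write
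$F(u)=|u|^{p-1}u$, $\langle f,g\rangle=\int f\bar g\,dx$, and $\|\cdot\|_q$
for the norm of $L^q(\R^n)$. The conserved quantities are the mass
$\|u\|_2^2$ and the energy
$$\E(u)=\frac12\langle Au,u\rangle-\frac{\mu}{p+1}\|u\|_{p+1}^{p+1},$$
so the energy space is $H^{1/2}(\R^n)$. The power $p=1+\frac2n$ is $L^2$
critical and $p=1+\frac2{n-1}$ is energy critical. Except in the Appendix we
assume
\begin{equation}\label{range}
1<p<1+\frac2{n-1},\qquad\hbox{that is,}\qquad a:=\frac{(n-1)(p-1)}2\in(0,1).
\end{equation}
In particular $p<3$. A \emph{solution} on an interval $I$ is a function
$u\in L^\infty_{loc}(I;H^{1/2}_{rad})$ that satisfies the equation in the
sense of distributions. Since $H^{1/2}\subset L^{p+1}$, it has
$\partial_tu\in L^\infty_{loc}(I;H^{-1/2})$. Hence it is continuous in $L^2$,
it is weakly continuous in $H^{1/2}$, and it satisfies Duhamel's formula.

Bellazzini, Georgiev and Visciglia \cite[Theorem 0.1]{BGV} solved the focusing
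problem locally in $H^1_{rad}$ in the range \eqref{range}, and globally for
$p<1+\frac2n$. For larger $p$ they left open whether a bound in $H^{1/2}$
allows one to continue the solution, and they took this as a hypothesis in
their stability theorem. Hidano and Wang \cite[Theorem 1.2]{HW} lowered the
local theory for HW to $H^s_{rad}$, $s>\frac12$, with a lifespan that depends
on a norm above $H^{1/2}$. They point out that the case $s=\frac12$ is open
for $n\geq 2$. (Well-posedness in $H^{1/2}$ is sometimes quoted from
\cite{BGV}, as in \cite{GL}, but it is not proved there.) Our main result
settles both questions in the whole range \eqref{range}.

\begin{thm}\label{main}
Let $n\geq2$, $m\in\{0,1\}$, $\mu=\pm1$ and $1<p<1+\frac2{n-1}$. For every
$K>0$ there is $T=T(K)>0$ such that the following holds for all
$f\in H^{1/2}_{rad}(\R^n)$ with $\|f\|_{H^{1/2}}\leq K$.
\begin{itemize}
\item[(i)] Problem \eqref{eq} has a solution $u\in C([-T,T];H^{1/2}_{rad})$
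with $\|u(t)\|_{H^{1/2}}\leq 2K$, and mass and energy are conserved. It is
unique in $L^\infty(I;H^{1/2}_{rad})$ for every interval
$0\in I\subset[-T,T]$.
\item[(ii)] The map $f\mapsto u$ is continuous from $H^{1/2}_{rad}$ to
$C([-T,T];H^{1/2})$. If $a<\gamma<1$ and $u,v$ are two such solutions with
$\|u(0)-v(0)\|_2=\delta>0$, then
\begin{equation}\label{almostlip}
\sup_{|t|\leq T}\|u(t)-v(t)\|_2\leq
C\delta\exp\big(C\ln^\gamma(e+\delta^{-1})\big),\qquad C=C(K,\gamma).
\end{equation}
\item[(iii)] If $f\in H^s$ with $\frac12<s\leq1$, then $u\in C([-T,T];H^s)$.
\end{itemize}
In particular, if $(-T_-,T_+)$ is the maximal interval of existence and
$T_\pm<\infty$, then $\|u(t)\|_{H^{1/2}}\to\infty$ as $t\to\pm T_\pm$. The
solution is global if $\mu=-1$, or if $p<1+\frac2n$.
\end{thm}

A radial $H^{1/2}$ function fails by a logarithm to satisfy
$|u|^{p-1}\leq C|x|^{-a}$. For the cubic equation on the line a logarithmic
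loss can be handled by the arguments of Yudovich \cite{Yu} and
Brezis--Gallou\"et \cite{BG}; see \cite{GG,KLR}. In higher dimension,
\cite{BGV} combines the logarithm with a Kato smoothing estimate. This raises
it to the power $\frac{p-1}{2(1-a)}$, which is less than one only for
$p<1+\frac2n$. We use smoothing only for the part of $|u|^{p-1}$ that lies
below $C|x|^{-a}$. The rest is large only when energy sits close to the
origin. A Morawetz estimate at the level of $H^{1/2}$, with no logarithmic
loss (Proposition \ref{morawetz}), limits the time during which this can
happen. The power of the logarithm then drops to any $\gamma>a$.

Theorem \ref{main} removes the hypothesis from the stability theorem of
\cite{BGV}, and it allows perturbations in the energy space. For $m=\mu=1$,
let $\mathcal B_r$ be the set of radial minimizers of $\E$ on
$\{v\in H^{1/2}:\|v\|_2^2=r,\ \|v\|_{H^{1/2}}\leq1\}$. These are the ground
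states constructed in \cite[Theorem 0.2]{BGV}.

\begin{cor}\label{stab}
Let $m=\mu=1$, $1+\frac2n<p<1+\frac2{n-1}$, and let $r>0$ be small. For every
$\epsilon>0$ there is $\delta>0$ with the following property. If
$f\in H^{1/2}_{rad}$ and ${\rm dist}_{H^{1/2}}(f,\mathcal B_r)<\delta$, then
the solution of sNLS is global and
${\rm dist}_{H^{1/2}}(u(t),\mathcal B_r)\leq\epsilon$ for all $t$.
\end{cor}

We turn to blow-up. Set
$$\Pp(u)=\frac12\int\frac{|\xi|^2}{\sqrt{m^2+|\xi|^2}}|\hat u|^2d\xi
-\frac{n(p-1)}{2(p+1)}\|u\|_{p+1}^{p+1}.$$
For the dispersion $(-\Delta)^s$ with $\frac12<s<1$, Boulenger, Himmelsbach
and Lenzmann \cite{BHL} adapted the localized virial method of Ogawa and
Tsutsumi \cite{OT} and proved finite time blow-up of radial solutions in the
$L^2$ supercritical case. Nguyen and Dinh \cite{ND} have recently done the
same at the $L^2$ critical power, again for $\frac12<s<1$. Both proofs end
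with a differential inequality $y'\geq cy^{2s}$, which is linear when
$s=\frac12$. Accordingly, for supercritical HW, \cite[Theorem 0.3]{BGV} gives
only an alternative between blow-up and exponential growth. For $L^2$ critical
HW, special blow-up solutions are constructed in \cite{KLR,GL}, and Park
\cite{Pa} obtains blow-up for a class of negative energy solutions in
dimension one. For the boson star equation see \cite{FL}. The next theorem
excludes growth in infinite time.

\begin{thm}\label{blow}
Let $n\geq2$, $m\in\{0,1\}$, $\mu=1$ and $1+\frac2n\leq p<1+\frac2{n-1}$. Let
$u$ be the maximal solution with datum $f\in H^{1/2}_{rad}(\R^n)$. If
$\sup_{0\leq t<T_+}\Pp(u(t))<0$, then $T_+<\infty$, and likewise for negative
times. In particular, $\E(f)<0$ implies $T_+<\infty$ and $T_-<\infty$.
\end{thm}

So, within \eqref{range}, all radial solutions of the focusing equation are
global if and only if $p<1+\frac2n$. For HW we can say more. Let $Q$ be the
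positive radial ground state of $\sqrt{-\Delta}\,Q+Q=Q^p$ (see \cite{FLS}),
and let
$$\mathcal I_r=\inf\{\E(v):v\in H^{1/2},\ \|v\|_2^2=r,\ \Pp(v)=0\}.$$
This is the level used in \cite{BGV}, up to the additive constant $r/2$.

\begin{cor}\label{dich}
Let $m=0$, $\mu=1$ and $f\in H^{1/2}_{rad}(\R^n)$.
\begin{itemize}
\item[(i)] Let $p=1+\frac2n$. If $\|f\|_2<\|Q\|_2$, the solution is global. If
$f=\lambda Q$ with $\lambda>1$, then $T_\pm<\infty$.
\item[(ii)] Let $1+\frac2n<p<1+\frac2{n-1}$, $\|f\|_2^2=r>0$ and
$\E(f)<\mathcal I_r$. If $\Pp(f)>0$, the solution is global. If $\Pp(f)<0$,
then $T_\pm<\infty$. Every radial minimizer for $\mathcal I_r$ is a limit in
$H^{1/2}$ of data with $T_\pm<\infty$.
\end{itemize}
\end{cor}

The proof of Theorem \ref{blow} uses the resolvent form of the virial identity
from \cite{KLR,BHL}. As in \cite{ND}, the weight is exponential, and the
resulting weighted kinetic energy is compared with Sobolev norms on dyadic
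annuli. At radius $R$ this gives growth at the rate $e^{ct/R}$. We pass the
growth from $R$ to $R/2$ in a time of order $R$, and these times have a finite
sum. Virial estimates along shrinking radii are also used by Liu \cite{Liu}
for the Zakharov system.

We prove nothing for non-radial data or for $n=1$. In the Appendix we show
that Theorem \ref{main} is false, as stated, for focusing HW at
$p=1+\frac2{n-1}$. Whether this power admits a local theory in
$H^{1/2}_{rad}$ with a lifespan that depends on the profile of the datum
remains open.

\section{The Cauchy theory in the energy space}

Constants may always depend on $n$, $p$ and on fixed exponents such as
$\gamma,\theta,\sigma$. We identify a radial function with its profile in
$r=|x|$. We often use Hardy's inequality
$\||x|^{-\alpha}u\|_2\leq C\|u\|_{\dot H^\alpha}$, $0\leq\alpha<\frac n2$, and
the Strauss inequality (see \cite{BGV,CO})
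\begin{equation}\label{strauss}
|x|^{\frac{n-1}2}|u(x)|\leq C_s\|u\|_{H^s},\qquad u\in H^s_{rad},\quad
s>\tfrac12 .
\end{equation}
We denote by $u^*$ the Hardy--Littlewood maximal function. The map
$u\mapsto u^*$ is bounded on $L^2(\omega\,dx)$ for every $A_2$ weight $\omega$
\cite[Chapter V]{St}. This applies to $|x|^c$ with $|c|<n$. Since $n\geq2$, it
also applies, uniformly in $R>0$, to
$$\omega_R(x)=1-e^{-|x|/R}\simeq\min\{|x|/R,1\}.$$

\subsection{Inequalities on Dyadic Annuli}\label{annuli}

For $\kappa>0$ put $S_\kappa=\kappa^2(\kappa^2-\Delta)^{-1}$ and
$\Theta_\kappa=\kappa^{-1}\nabla S_\kappa$. The kernels of both operators are
bounded by $C\kappa|x|^{1-n}e^{-\kappa|x|/2}$, so
\begin{equation}\label{max}
|S_\kappa u|+|\Theta_\kappa u|\leq Cu^*.
\end{equation}
We measure kinetic energy by the nonnegative density
$$\Gamma[u](x)=\frac4\pi\int_m^\infty\sqrt{1-m^2/\kappa^2}\,
|\Theta_\kappa u(x)|^2d\kappa .$$
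Plancherel's theorem gives
\begin{equation}\label{total}
\int\Gamma[u]\,dx=\int\frac{|\xi|^2}{\sqrt{m^2+|\xi|^2}}|\hat u|^2d\xi
\leq\|u\|_{\dot H^{1/2}}^2 .
\end{equation}
Let $J=(\frac12,2)$. The letter $\rho$ always runs over $2^{\mathbb Z}$, and
$\Omega_\rho=\{\rho/2<|x|<2\rho\}$. For radial $u$ we define the local mass and
the local energy by
$$\ell_\rho=\int_{\Omega_\rho}|u|^2dx,\qquad
k_\rho=\rho^{n-1}\|u(\rho\,\cdot)\|^2_{H^{1/2}(J)},$$
and we set $\D_\theta(u)=\sum_\rho\rho^{-\theta}k_\rho$. The first lemma is a
counterpart for $s=\frac12$ of the transfer estimate in \cite{ND}.

\begin{lem}\label{transfer}
Let $\omega=|x|^{-\theta}$ with $0\leq\theta<1$, or $\omega=\omega_R$. For
$u\in H^{1/2}_{rad}$ we have, with $C$ independent of $R$,
\begin{equation}\label{tr}
\sum_\rho\omega(\rho)k_\rho\leq
C\int\omega\,\big(\Gamma[u]+(m+|x|^{-1})|u|^2\big)dx .
\end{equation}
In particular $\sum_\rho k_\rho\leq C\|u\|_{H^{1/2}}^2$.
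\end{lem}

\begin{proof}
Let $U(x,y)=S_{1/y}u(x)$ for $y>0$. This is an extension of $u$, radial in
$x$. With $\kappa=1/y$ we have $\nabla_xU=\kappa\Theta_\kappa u$ and
$\partial_yU=2\kappa\,\Theta_\kappa\cdot\Theta_\kappa u$. By \eqref{max} and
the weighted maximal inequality,
$$\int_0^\infty\!\!\int\omega|\nabla_{x,y}U|^2dx\,dy
\leq C\int_0^\infty\!\!\int\omega|\Theta_\kappa u|^2dx\,d\kappa
\leq C\int\omega\,(\Gamma[u]+m|u|^2)\,dx .$$
In the last step we used \eqref{max} for $\kappa<2m$. Apply the trace and
Poincar\'e inequalities on the rectangle $J\times(0,1)$ to the function
$(z,y)\mapsto U(\rho z,\rho y)$. This gives
$$k_\rho\leq C\int_0^\rho\!\!\int_{\Omega_\rho}|\nabla_{x,y}U|^2dx\,dy
+C\rho^{-1}\ell_\rho .$$
Since $\omega\simeq\omega(\rho)$ on $\Omega_\rho$, summation proves
\eqref{tr}. The last claim follows by taking $\omega=1$ and using
\eqref{total} and Hardy's inequality.
\end{proof}

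\begin{lem}\label{oned}
For radial $u,w$, for $2\leq q<\infty$ and for $L\geq1$ we have
\begin{gather}
\int_{\Omega_\rho}|u|^qdx\leq(Cq)^{q/2}\,\ell_\rho\,
(\rho^{1-n}k_\rho)^{\frac{q-2}2},\label{GN}\\
|x|^{n-1}|u(x)|^2\leq C\big(Lk_\rho+e^{-L}\|u\|_2\|\nabla u\|_2\big),
\qquad x\in\Omega_\rho,\label{BGin}\\
\big\||x|^{a/2}|w|^p\big\|_2\leq
C\|w\|_{H^{1/2}}^{p-1}\big\||x|^{-a/2}w\big\|_2 .\label{wGN}
\end{gather}
\end{lem}

\begin{proof}
Let $g$ be the image of $u(\rho\,\cdot)|_J$ under a fixed extension operator
from $J$ to $\R$ that is bounded on $L^2$, $H^{1/2}$ and $H^1$. The
Hausdorff--Young and H\"older inequalities give
$\|g\|_{L^q}\leq C\sqrt q\,\|g\|_{H^{1/2}}$. By scaling we obtain the known
inequality (see \cite{Oz})
$$\|g\|_{L^q}^q\leq(Cq)^{q/2}\|g\|_{L^2}^2\|g\|_{\dot H^{1/2}}^{q-2},$$
and \eqref{GN} follows. Next let $\lambda=\|g'\|_{L^2}/\|g\|_{L^2}$, and split
$\int|\hat g|$ at $|\xi|=\lambda e^{-L}$ and $|\xi|=\lambda e^{L}$. By
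Cauchy--Schwarz,
$$\|g\|_{L^\infty}^2\leq CL\|g\|_{\dot H^{1/2}}^2
+Ce^{-L}\|g\|_{L^2}\|g'\|_{L^2}.$$
Since $\rho^{n-1}\|g\|_{L^2}\|g'\|_{L^2}\leq
C(k_\rho+\|u\|_2\|\nabla u\|_2)$, this proves \eqref{BGin}. Finally,
\eqref{GN} with $q=2p$ gives
$$\int|x|^a|w|^{2p}dx\leq C\sum_\rho\rho^{-a}\ell_\rho(w)\,k_\rho(w)^{p-1},$$
and \eqref{wGN} follows from Lemma \ref{transfer}.
\end{proof}

The next lemma moves the logarithmic loss off the singular weight $|x|^{-a}$
and onto a factor that does not depend on $x$.

\begin{lem}\label{split}
Let $a<\gamma<1$, $\theta=a/\gamma$ and $L\geq1$. Let $u$ be radial with
$\|u\|_{H^{1/2}}\leq K$. There is a set $\Sigma\subset\R^n$ such that, with
$C=C(K)$,
\begin{gather}
|u(x)|^{p-1}\leq C|x|^{-a}+C\big(L\D_\theta(u)\big)^\gamma
\quad\hbox{for }x\notin\Sigma,\label{good}\\
\big\||x|^{a/2}|u|^p\big\|_{L^2(\Sigma)}\leq Ce^{-L}.\label{bad}
\end{gather}
If $\|u\|_{H^1}\leq e^L$, we may take $\Sigma=\emptyset$.
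\end{lem}

\begin{proof}
Suppose that $x\in\Omega_\rho$ and $|x|^{n-1}|u(x)|^2\leq C(1+Lk_\rho)$. Since
$\frac{p-1}2\leq a<\gamma$,
$$|u(x)|^{p-1}\leq C\rho^{-a}(1+Lk_\rho)^\gamma
\leq C\rho^{-a}+C(L\rho^{-\theta}k_\rho)^\gamma ,$$
so \eqref{good} holds at $x$. By \eqref{BGin}, this proves the last assertion.

In general, let
$\Sigma_\rho=\{x\in\Omega_\rho:|u(x)|^2>C_1L\rho^{1-n}k_\rho\}$ and
$\Sigma=\bigcup_\rho\Sigma_\rho$. Then \eqref{good} holds. We use Chebyshev's
inequality and \eqref{GN} with $q=2p+2L\leq8L$. If $C_1$ is large, we get
$$\int_{\Sigma_\rho}|u|^{2p}dx\leq
\frac{(8CL)^{p+L}}{(C_1L)^L}\,\ell_\rho\,\rho^{-2a}k_\rho^{p-1}
\leq C(K)e^{-2L}\rho^{-2a}\ell_\rho .$$
Multiply by $\rho^a$, sum over $\rho$ and use Hardy's inequality. This gives
\eqref{bad}.
\end{proof}

\subsection{The Localized Virial}\label{virialsec}

We call $\varphi\in C^3([0,\infty))$ \emph{admissible} if it is real,
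$\varphi'(0)=0$, and $\varphi''$ and $\varphi'''$ decay exponentially. We
regard it as a radial function on $\R^n$. Then $\nabla\varphi$ and
$\Delta\varphi$ belong to $W^{1,\infty}$, and
\begin{equation}\label{lapl}
\Delta\varphi=\varphi''+(n-1)\frac{\varphi'}r,\qquad
r|\nabla\Delta\varphi|\leq r|\varphi'''|
+(n-1)\Big|\varphi''-\frac{\varphi'}r\Big| .
\end{equation}
Set $M_\varphi(u)=2\Imm\int\bar u\,\nabla\varphi\cdot\nabla u\,dx$.

\begin{lem}\label{Mbound}
$M_\varphi$ extends to a continuous quadratic form on $H^{1/2}_{rad}$, and
$$|M_\varphi(u)|\leq C\sum_\rho k_\rho\sup_{\rho/2<r<2\rho}
\big(|\varphi'(r)|+r|\varphi''(r)|\big).$$
\end{lem}

\begin{proof}
Take $\chi\in C_c^\infty(J)$ with $\sum_\rho\chi(r/\rho)=1$ for $r>0$. For
$u\in H^1_{rad}$, the piece of $M_\varphi(u)$ at scale $\rho$ is a constant
times $\rho^{n-1}\Imm\int\psi\bar gg'\,dz$. Here
$\psi(z)=\chi(z)z^{n-1}\varphi'(\rho z)$, and $g$ is the extension used in
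Lemma \ref{oned}. The integral is bounded by
$\|\psi g\|_{H^{1/2}}\|g\|_{H^{1/2}}\leq
C\|\psi\|_{W^{1,\infty}}\|g\|_{H^{1/2}}^2$. We conclude by Lemma
\ref{transfer} and density.
\end{proof}

Since $H^1\subset L^{2p}$, a solution in $C(I;H^1_{rad})$ belongs to
$C^1(I;L^2)$. It therefore conserves mass and energy.

\begin{prop}\label{virial}
Let $\varphi$ be admissible and $0\leq c<2$. Let $\omega\geq 0$ be a bounded
function such that
$$|x||\nabla\Delta\varphi|\leq C_0\,\omega,\qquad \omega\leq\Lambda|x|^{1-c}.$$
Then every solution $u\in C(I;H^1_{rad})$ satisfies, with $C=C(n,c,C_0)$,
\begin{multline*}
\Big|\frac d{dt}M_\varphi(u)-2\int\varphi''\,\Gamma[u]\,dx
+2\mu\frac{p-1}{p+1}\int\Delta\varphi\,|u|^{p+1}dx\Big|\\
\leq\frac12\int\omega\,\Gamma[u]\,dx+C\Lambda\int|x|^{-c}|u|^2dx .
\end{multline*}
\end{prop}

\begin{proof}
We first derive the identity of \cite[Lemma 2.1]{BHL} for our weights and for
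both values of $m$. The operator
$B=\nabla\varphi\cdot\nabla+\frac12\Delta\varphi$ maps $H^1$ to $L^2$ and is
antisymmetric, and $M_\varphi(u)=2\Imm\langle Bu,u\rangle$. Hence
$$\frac d{dt}M_\varphi(u)=4\Imm\langle Bu,\partial_tu\rangle
=4\Ree\langle Bu,Au\rangle
-2\mu\frac{p-1}{p+1}\int\Delta\varphi\,|u|^{p+1}dx .$$
Let $v=(A^2+\lambda)^{-1}u\in H^3_{rad}$. Then
$Au=\frac1\pi\int_0^\infty\lambda^{-1/2}A^2v\,d\lambda$ as an improper integral
in $L^2$. We write $u=A^2v+\lambda v$, use the antisymmetry of $B$ and
integrate by parts. Since $v$ is radial, this gives
$$\Ree\langle Bu,A^2v\rangle=\lambda\Ree\langle Bv,-\Delta v\rangle
=\lambda\int\Big(\varphi''|\nabla v|^2
+\frac12\Ree\big(\bar v\,\nabla\Delta\varphi\cdot\nabla v\big)\Big)dx .$$
With $\kappa^2=m^2+\lambda$ we have $v=\kappa^{-2}S_\kappa u$ and
$\nabla v=\kappa^{-1}\Theta_\kappa u$. So the quantity to be estimated is at
most $\int|\nabla\Delta\varphi|\,j\,dx$, where
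$$j(x)=\frac4\pi\int_m^\infty\sqrt{1-m^2/\kappa^2}\,
|S_\kappa u(x)||\Theta_\kappa u(x)|\,\frac{d\kappa}\kappa .$$

We bound $|S_\kappa u|$ by \eqref{max}. For $\kappa>1/|x|$ we use
Cauchy--Schwarz, and for $\kappa<1/|x|$ we use the bound on the kernel of
$\Theta_\kappa$. Since
$$\int_0^{1/|x|}e^{-\kappa|x-y|/2}d\kappa\leq\frac{C}{|x|+|y|},$$
we obtain
$$j\leq Cu^*\big(\sqrt{|x|\Gamma[u]}+\mathcal Ku\big),\qquad
\mathcal Ku(x)=\int\frac{|u(y)|\,dy}{|x-y|^{n-1}(|x|+|y|)} .$$
It follows that
$$\int|\nabla\Delta\varphi|\,j\,dx\leq\frac12\int\omega\,\Gamma[u]\,dx
+C\Lambda\int|x|^{-c}(u^*+\mathcal Ku)^2dx .$$

It remains to check that $\mathcal K$ is bounded on $L^2(|x|^{-c}dx)$. Let
$\alpha=\frac12+\frac c4\in[\frac12,1)$. Then
$|x|^{-c/2}|y|^{c/2}(|x|+|y|)^{-1}\leq|x|^{-\alpha}|y|^{\alpha-1}$. The kernel
$|x|^{-\alpha}|x-y|^{1-n}|y|^{\alpha-1}$ is a multiple of the kernel of
$$\big(|x|^{-\alpha}(-\Delta)^{-\frac\alpha2}\big)
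\big((-\Delta)^{-\frac{1-\alpha}2}|x|^{-(1-\alpha)}\big).$$
Both factors are bounded on $L^2$ by Hardy's inequality.
\end{proof}

\subsection{Linear Estimates}

We write $L^q_IL^2$ for $L^q(I;L^2(\R^n))$. Let $0\leq\sigma<1$, $|I|\leq1$ and
$t_0\in I$. The solution of $\im\partial_tw-Aw=G_1+G_2$ belongs to $C(I;L^2)$
and satisfies
\begin{multline}\label{kato}
\|w\|_{L^\infty_IL^2}
+|I|^{-\frac{1-\sigma}2}\big\||x|^{-\sigma/2}w\big\|_{L^2_IL^2}\\
\leq C\Big(\|w(t_0)\|_2
+|I|^{\frac{1-\sigma}2}\big\||x|^{\sigma/2}G_1\big\|_{L^2_IL^2}
+\|G_2\|_{L^1_IL^2}\Big)
\end{multline}
whenever the right side is finite. For $m=0$ and $G_2=0$ this is
\cite[Proposition 3.2]{HW}, which holds for all $n\geq2$ and needs no symmetry.
The term $G_2$ is handled by Minkowski's inequality. For $m=1$ we move the
$L^2$ bounded operator $A-\sqrt{-\Delta}$ into $G_2$, as in \cite{BGV}, and use
Gronwall's lemma. Continuity in time follows by density.

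\begin{lem}\label{gronwall}
Let $|I|\leq1$ and $t_0\in I$. Let $w\in C(I;L^2)$, with
$|x|^{-a/2}w\in L^2_IL^2$, solve $\im\partial_tw-Aw=G_1+G_2$, where
$$\big\||x|^{a/2}G_1(t)\big\|_2\leq\Lambda\big\||x|^{-a/2}w(t)\big\|_2
+\epsilon,\qquad\|G_2(t)\|_2\leq h(t)\|w(t)\|_2 .$$
Then, with $C=C(\Lambda)$,
$$\|w\|_{L^\infty_IL^2}\leq C\exp\Big(C\int_Ih\,dt\Big)
\big(\|w(t_0)\|_2+\epsilon\big).$$
\end{lem}

\begin{proof}
Cut $I$ into at most $C(1+\int_Ih)$ intervals $I'$ on which
$\Lambda|I'|^{1-a}$ and $\int_{I'}h$ are small. On each of them, \eqref{kato}
with $\sigma=a$ gives
$\|w\|_{L^\infty_{I'}L^2}\leq C(\|w(t')\|_2+\epsilon)$ for any $t'\in I'$. Now
iterate.
\end{proof}

We recall the local theory in $H^1_{rad}$ from \cite{BGV}, which works for both
signs of $\mu$. Let $\|w\|_X$ be the left side of \eqref{kato} with
$\sigma=a$. On the set of radial $u$ with $\|u\|_X+\|\nabla u\|_X\leq b$,
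inequality \eqref{strauss} gives $|u|^{p-1}\leq Cb^{p-1}|x|^{-a}$. Take
$b=C\|f\|_{H^1}$ with $C$ large, and let $|I|^{1-a}b^{p-1}$ be small. By
\eqref{kato}, the Duhamel map preserves this set and is a contraction for
$\|\cdot\|_X$. We obtain a solution $u\in C(I;H^1_{rad})$ with
$|x|^{-a/2}\nabla u\in L^2_IL^2$. It is unique in $C(I;H^1_{rad})$, by
\eqref{strauss} and Lemma \ref{gronwall}. It can be continued as long as its
$H^1$ norm stays bounded.

\subsection{A Morawetz Estimate in $H^{1/2}$}

In this subsection and the next, $|I|\leq1$ and $u$ is a solution on $I$ with
$\|u\|_{L^\infty_IH^{1/2}}\leq K$. Constants may depend on $K$.

We first estimate the error term of Proposition \ref{virial}. It involves no
derivatives, so logarithmic losses do no harm here. Let $P_N$, for
$N\in2^{\mathbb N}\cup\{1\}$, be the Fourier multiplier with symbol
$\zeta(\xi/N)$. Here $\zeta$ is smooth and radial, $0\leq\zeta\leq1$,
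$\zeta=1$ for $|\xi|\leq1$, and $\zeta=0$ for $|\xi|\geq2$.

\begin{prop}\label{low}
For $0<\theta<1$ we have $\int_I\int|x|^{-1-\theta}|u|^2dx\,dt\leq C$.
\end{prop}

\begin{proof}
Let $\Pi_Ng=(g-P_Ng,\ N^{-1}\nabla P_Ng)$. Then $|\Pi_Ng|\leq Cg^*$ and
$|\Pi_Ng|\leq CN^{-1}(\nabla g)^*$. Indeed, $\Pi_Ng$ is obtained from
$N^{-1}\nabla g$ by convolution with a kernel that is bounded by
$CN|x|^{1-n}(1+N|x|)^{-2}$. The function $Z=\Pi_Nu$ satisfies
$$\im\partial_tZ-AZ=G:=-\mu\Pi_NF(u),\qquad
\|Z\|_{L^\infty_IL^2}\leq CN^{-1/2}.$$
Also $|x|^{-a/2}Z\in L^\infty_IL^2$ by Hardy's inequality.

Put $L=\ln(eN)$. By \eqref{BGin} we have $|P_Nu|^{p-1}\leq CL|x|^{-a}$.
Therefore
\begin{gather*}
|F(u)-F(P_Nu)|\leq CL|x|^{-a}|u-P_Nu|+C|u-P_Nu|^p,\\
N^{-1}|\nabla F(P_Nu)|\leq CL|x|^{-a}|Z| .
\end{gather*}
We apply the first bound on $\Pi_N$ to $F(u)-F(P_Nu)$, and the second one to
$F(P_Nu)$. The weighted maximal inequality and \eqref{wGN} give
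\begin{equation}\label{GZ}
\big\||x|^{a/2}G(t)\big\|_2\leq CL\big\||x|^{-a/2}Z(t)\big\|_2 .
\end{equation}

Cut $I$ into at most $CL^{1/(1-a)}$ intervals $I'$ with $L|I'|^{1-a}$ small. On
each of them, \eqref{kato} and \eqref{GZ} give
$\||x|^{-a/2}Z\|_{L^2_{I'}L^2}\leq CN^{-1/2}$. The bound on $Z$ in $L^2$ holds
at all times, so these estimates simply add up. Using \eqref{GZ} again, we find
$$\big\||x|^{a/2}G\big\|_{L^2_IL^2}\leq CL^bN^{-1/2}$$
for some $b=b(a)$. Now fix $\max\{a,\theta\}<\sigma<1$. Apply \eqref{kato} with
$G_1=G\mathbf 1_{|x|<1}$ and $G_2=G\mathbf 1_{|x|\geq1}$. We obtain
$$\big\||x|^{-\sigma/2}(u-P_Nu)\big\|_{L^2_IL^2}\leq CL^bN^{-1/2}.$$
The same bound then holds for $(P_{2N}-P_N)u$.

If $\hat g$ is supported in $|\xi|\leq4N$, then
$$\big\||x|^{-\frac{1+\theta}2}g\big\|_2\leq
CN^{\frac{1+\theta-\sigma}2}\big\||x|^{-\sigma/2}g\big\|_2 .$$
To see this we may assume $N=1$, by scaling. The region $|x|\geq1$ is trivial.
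For $|x|<1$ we write $g=\psi*g$ with $\psi$ in the Schwartz class, and we get
$|g(x)|\leq C\||y|^{-\sigma/2}g\|_2$. This suffices, since $1+\theta<n$.

Hence
$$\big\||x|^{-\frac{1+\theta}2}(P_{2N}-P_N)u\big\|_{L^2_IL^2}\leq
C\ln^b(eN)\,N^{\frac{\theta-\sigma}2},$$
which is summable in $N$. The remaining term $P_1u$ is bounded in
$L^2\cap L^\infty$.
\end{proof}

\begin{prop}\label{morawetz}
If $u\in C(I;H^1_{rad})$ and $0<\theta<1$, then
$\int_I\D_\theta(u(t))\,dt\leq C$. The constant depends on $K$ but not on the
$H^1$ norm of $u$.
\end{prop}

\begin{proof}
For $\epsilon>0$ let $\omega=(r+\epsilon)^{-\theta}$. Define $\varphi$ by
$\varphi''=\omega e^{-r}$ and $\varphi'(0)=0$. Then $\varphi$ is admissible,
and uniformly in $\epsilon$ we have
$$\varphi''\geq\omega-1,\qquad
0\leq\frac{\varphi'}r\leq\frac{\omega}{1-\theta},\qquad
r|\varphi'''|\leq\omega,\qquad\varphi'+r\varphi''\leq C .$$
Hence $|M_\varphi(u)|\leq C$, by Lemmas \ref{Mbound} and \ref{transfer}. By
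\eqref{lapl} we have $|\Delta\varphi|+r|\nabla\Delta\varphi|\leq C\omega$. So
Proposition \ref{virial} applies with $c=1+\theta$ and $\Lambda=1$. The
nonlinear term is estimated by \eqref{GN}:
$$\int|x|^{-\theta}|u|^{p+1}dx\leq
C\sum_\rho\rho^{-\theta-a}\ell_\rho k_\rho^{\frac{p-1}2}
\leq C+C\int|x|^{-1-\theta}|u|^2dx .$$
Together with \eqref{total}, this yields
$$\int\omega\,\Gamma[u]\,dx\leq\frac d{dt}M_\varphi(u)+C
+C\int|x|^{-1-\theta}|u|^2dx .$$
We integrate in time, use Proposition \ref{low} and let $\epsilon\to0$. Thus
$\int_I\int|x|^{-\theta}\Gamma[u]\,dx\,dt\leq C$. Lemma \ref{transfer} and
Proposition \ref{low} complete the proof.
\end{proof}

\subsection{Propagation of Regularity and Comparison of Solutions}

Fix $a<\gamma<1$ and $\theta=a/\gamma$, and assume $0\in I$.

\begin{prop}\label{H1}
If $I$ is compact and $u\in C(I;H^1_{rad})$ has datum $f$, then
$$\|u\|_{L^\infty_IH^1}\leq
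C\|f\|_{H^1}\exp\big(C\ln^\gamma(e+\|f\|_{H^1})\big).$$
\end{prop}

\begin{proof}
Let $L=\ln(e+\|u\|_{L^\infty_IH^1})$. We have
$|\nabla F(u)|\leq p|u|^{p-1}|\nabla u|$, and \eqref{good} holds with
$\Sigma=\emptyset$. So Lemma \ref{gronwall} applies to $w=\nabla u$, with
$\Lambda=C$, $\epsilon=0$ and $h=C(L\D_\theta(u))^\gamma$. By H\"older's
inequality and Proposition \ref{morawetz}, $\int_Ih\leq CL^\gamma$. With
conservation of mass this gives
$$\|u\|_{L^\infty_IH^1}\leq C\|f\|_{H^1}e^{CL^\gamma}.$$
In particular $L\leq\ln(e+\|f\|_{H^1})+CL^\gamma$. Since $\gamma<1$, it follows
that $L\leq C\ln(e+\|f\|_{H^1})$.
\end{proof}

In the next statement only one of the two solutions needs the Morawetz bound.
This is the reason why uniqueness is unconditional.

\begin{prop}\label{compare}
Assume that $\int_I\D_\theta(u)\,dt\leq K_1$. Let $v$ be any solution with
$\|v\|_{L^\infty_IH^{1/2}}\leq K$. Then for every $L\geq1$,
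$$\|u-v\|_{L^\infty_IL^2}\leq Ce^{CL^\gamma}
\big(\|u(0)-v(0)\|_2+e^{-L}\big),\qquad C=C(K,K_1).$$
Consequently $u=v$ if $u(0)=v(0)$, and otherwise \eqref{almostlip} holds
on $I$.
\end{prop}

\begin{proof}
Let $w=v-u$. Then $|F(v)-F(u)|\leq C(|u|^{p-1}|w|+|w|^p)$. Let
$\Sigma=\Sigma(t)$ be the set of Lemma \ref{split} for $u(t)$. On $\Sigma$ we
use $|u|^{p-1}|w|\leq|u|^p+|w|^p$, and off $\Sigma$ we use \eqref{good}. Thus
$$|F(v)-F(u)|\leq C\big(|x|^{-a}|w|+|w|^p+\mathbf 1_\Sigma|u|^p\big)
+C\big(L\D_\theta(u)\big)^\gamma|w| .$$
Split $F(v)-F(u)$ into two terms accordingly. We have
$|x|^{-a/2}w\in L^\infty_IL^2$ by Hardy's inequality. By \eqref{wGN} and
\eqref{bad}, Lemma \ref{gronwall} applies with $\Lambda=C$,
$\epsilon=Ce^{-L}$ and $\int_Ih\leq CL^\gamma$. This proves the estimate. For
the consequences, let $L\to\infty$ or take $L=\ln(e+\delta^{-1})$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

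We follow the usual scheme for passing to the energy space; see
\cite[Chapter 3]{Ca}. We use two facts. First, $H^{s_0}\subset L^{p+1}$ for
some $s_0<\frac12$. Second, the Hilbert norm
\begin{equation}\label{Hnorm}
\|u\|_{\mathcal H}^2:=\langle Au,u\rangle+\|u\|_2^2
=2\E(u)+\|u\|_2^2+\frac{2\mu}{p+1}\|u\|_{p+1}^{p+1}
\end{equation}
satisfies
$\|u\|_{H^{1/2}}^2\leq\|u\|_{\mathcal H}^2\leq2\|u\|_{H^{1/2}}^2$.

\medskip\noindent\emph{Step 1: a uniform time for $H^1$ data.}
Let $f\in H^1_{rad}$ with $\|f\|_{H^{1/2}}\leq K$. As long as
$\|u(t)\|_{H^{1/2}}\leq2K$, the equation gives
$\|u(t)-f\|_{H^{-1/2}}\leq C|t|$. By interpolation,
$\|u(t)-f\|_{p+1}\leq C|t|^{\frac12-s_0}$. Then \eqref{Hnorm} and the
conservation laws give
$$\|u(t)\|_{H^{1/2}}^2\leq2K^2+C(K)|t|^{\frac12-s_0}.$$
By continuity, there is $T_1=T_1(K)\in(0,\frac12]$ such that
$\|u(t)\|_{H^{1/2}}\leq2K$ for all $|t|\leq T_1$ at which the $H^1$ solution
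exists. By Proposition \ref{H1}, it exists on all of $[-T_1,T_1]$. This also
proves (iii) for $s=1$.

\medskip\noindent\emph{Step 2: existence and uniqueness.}
Let $f\in H^{1/2}_{rad}$ with $\|f\|_{H^{1/2}}\leq K$, and let $u_N$ be the
solution with datum $P_Nf$. By Propositions \ref{morawetz} and \ref{compare},
$(u_N)$ is a Cauchy sequence in $C([-T_1,T_1];L^2)$. It is bounded in
$H^{1/2}$, so it also converges in $C([-T_1,T_1];L^{p+1})$. The limit $u$ is a
solution, and
$$\|u(t)\|_{H^{1/2}}\leq2K,\qquad\|u(t)\|_2=\|f\|_2,\qquad
\E(u(t))\leq\E(f).$$
Each $k_\rho$ is weakly lower semicontinuous, so Fatou's lemma gives
$\int_{-T_1}^{T_1}\D_\theta(u)\,dt\leq C(K)$. Proposition \ref{compare} now
yields uniqueness and \eqref{almostlip}.

\medskip\noindent\emph{Step 3: conservation of energy and continuity.}
Let $T=\min\{T_1(K),\frac12T_1(2K)\}$ and $|t_0|\leq T$. The solution given by
Step 2 with datum $u(t_0)$ at time $t_0$ is defined on $[-T,T]$. By uniqueness
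it equals $u$. Hence $\E(f)\leq\E(u(t_0))$, and the energy is conserved.

Let $f_j\to f$ in $H^{1/2}_{rad}$ with $\|f_j\|_{H^{1/2}}\leq K$, let $v_j$ be
the corresponding solutions, and let $t_j\to t$ in $[-T,T]$. By
\eqref{almostlip}, $v_j(t_j)\to u(t)$ in $L^2$. Hence the convergence holds in
$L^{p+1}$, and weakly in $H^{1/2}$. By \eqref{Hnorm} the $\mathcal H$ norms
converge, so the convergence is strong in $H^{1/2}$. This proves that
$u\in C([-T,T];H^{1/2})$ and that $u$ depends continuously on $f$. So (i) and
(ii) hold.

\medskip\noindent\emph{Step 4: proof of {\rm(iii)} for $\frac12<s<1$.}
For every $\epsilon>0$, \eqref{almostlip} and Proposition \ref{H1} give
$$\|u-u_N\|_{L^\infty L^2}\leq C_\epsilon N^{-s+\epsilon},\qquad
\|u_N\|_{L^\infty H^1}\leq C_\epsilon N^{1-s+\epsilon}.$$
Interpolate these bounds for $u_{2N}-u_N$ and sum over $N$. It follows that
$u_N$ and $u$ are uniformly bounded in $L^\infty H^{s'}$ for
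$\frac12<s'<s$. By \eqref{strauss},
$|u|^{p-1}+|u_N|^{p-1}\leq C|x|^{-a}$. So Lemma \ref{gronwall} applies to
$u-u_N$ and to $\nabla u_N$, with $h=0$ and $\epsilon=0$. We obtain
\begin{align*}
\|(P_{2N}-P_N)u\|_{L^\infty L^2}
&\leq\|u-u_N\|_{L^\infty L^2}+CN^{-1}\|\nabla u_N\|_{L^\infty L^2}\\
&\leq C\big(\|f-P_Nf\|_2+N^{-1}\|\nabla P_Nf\|_2\big)=:b_N .
\end{align*}
Since $0<s<1$, we have $\sum_NN^{2s}b_N^2\leq C\|f\|_{H^s}^2$. Hence $P_Nu$
converges to $u$ in $C([-T,T];H^s)$.

\medskip
The blow-up alternative follows because $T$ depends only on $K$. If $\mu=-1$,
mass and energy control the $H^{1/2}$ norm. If $p<1+\frac2n$, the same is true
by the inequality
$\|u\|_{p+1}^{p+1}\leq C\|u\|_{\dot H^{1/2}}^{n(p-1)}\|u\|_2^{p+1-n(p-1)}$.
\qed

\section{Finite time blow-up for HW and sNLS}

In this section $\mu=1$ and $1+\frac2n\leq p<1+\frac2{n-1}$. Set
$$\nu=n(p-1)-2\geq0,\qquad\beta=\frac{2a}{3-p}\geq1 .$$
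Note that $\beta=1$ when $\nu=0$. Conservation of energy gives
\begin{equation}\label{PE}
\Pp(u(t))\leq\E(f)-\frac{\nu}{2(p+1)}\|u(t)\|_{p+1}^{p+1}.
\end{equation}
So the last assertion of Theorem \ref{blow} follows from the first. By the
symmetry $u(t)\mapsto\overline{u(-t)}$ it is enough to consider $t\geq0$.

\subsection{A Virial Inequality at Every Radius}

For $R>0$ define $\varphi_R$ by $\varphi_R'(r)=R(1-e^{-r/R})$. It is
admissible, and $\varphi_R''=1-\omega_R$. We have
$\varphi_R''\leq\varphi_R'/r\leq1$ and $r|\varphi_R'''|\leq\omega_R$. Using
\eqref{lapl}, we find
\begin{equation}\label{phiR}
0\leq n-\Delta\varphi_R\leq n\omega_R,\qquad
r|\nabla\Delta\varphi_R|\leq n\omega_R,\qquad
\varphi_R'+r\varphi_R''\leq2R\omega_R .
\end{equation}
We write $M_R=M_{\varphi_R}$ and $W_R(u)=\int\omega_R\Gamma[u]\,dx$. By
\eqref{total}, $W_R$ is continuous on $H^{1/2}$. It increases as $R$ decreases.

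In this subsection constants may depend on an upper bound for the mass, but
not on $R$. Since $\omega_R\leq\min\{1,|x|/R\}$, Lemmas \ref{transfer} and
\ref{Mbound} give
\begin{equation}\label{MW}
\sum_\rho\omega_R(\rho)k_\rho\leq C(W_R+1+R^{-1}),\qquad
|M_R|\leq C(RW_R+R+1).
\end{equation}
For solutions in $C(I;H^1_{rad})$ we apply Proposition \ref{virial} with
$\omega=\omega_R$, $c=0$ and $\Lambda=1/R$. By \eqref{total} and \eqref{phiR},
\begin{equation}\label{raw}
\frac d{dt}M_R(u)\leq4\Pp(u)-\frac32W_R(u)+\frac CR
+n\int\omega_R|u|^{p+1}dx .
\end{equation}

\begin{lem}\label{virineq}
For every $\eta\in(0,1)$ there is $C_\eta$ such that, for all $R>0$ and
$0\leq t<T_+$, the solution with datum $f\in H^{1/2}_{rad}$ satisfies
\begin{multline*}
M_R(u(t))-M_R(f)\leq\int_0^t\Big(4\Pp(u)-W_R(u)
+\eta\big(1+\nu\|u\|_{p+1}^{p+1}\big)\Big)d\tau\\
+C_\eta(R^{-1}+R^{-\beta})\,t .
\end{multline*}
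\end{lem}

\begin{proof}
All the terms are continuous on $H^{1/2}_{rad}$. By Theorem \ref{main}(ii) and
(iii), we may therefore assume $f\in H^1_{rad}$ and use \eqref{raw}.

Let $\epsilon=\eta\nu/n$. For $|x|\leq\epsilon R$ we have
$\omega_R\leq\epsilon$. So this region contributes at most
$\eta\nu\|u\|_{p+1}^{p+1}$ to the last term of \eqref{raw}. In the remaining
region we use \eqref{GN} and Young's inequality, with exponents
$\frac2{p-1}$ and $\frac2{3-p}$. For any $\eta'>0$,
\begin{align*}
n\int_{|x|>\epsilon R}\omega_R|u|^{p+1}dx
&\leq C\sum_{\rho>\epsilon R/2}\omega_R(\rho)\,\rho^{-a}\ell_\rho\,
k_\rho^{\frac{p-1}2}\\
&\leq\eta'\sum_\rho\omega_R(\rho)k_\rho
+C_{\eta'}\sum_{\rho>\epsilon R/2}\omega_R(\rho)\,\rho^{-\beta}
\ell_\rho^{\frac2{3-p}} .
\end{align*}
By \eqref{MW}, the first term is at most $\frac12W_R+\eta+R^{-1}$ if $\eta'$ is
small. For the second term, note that $\sum_\rho\ell_\rho^{2/(3-p)}\leq C$,
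because $\frac2{3-p}>1$. If $\nu>0$, then
$\omega_R(\rho)\rho^{-\beta}\leq(\epsilon R/2)^{-\beta}$ in the range of
summation. If $\nu=0$, then $\beta=1$, and
$\omega_R(\rho)\rho^{-1}\leq R^{-1}$ for every $\rho$.
\end{proof}

\subsection{Proof of Theorem \ref{blow}}

Suppose that $T_+=\infty$ and that $\Pp(u(t))\leq-\delta<0$ for all $t\geq0$.
Constants may now depend on $f$ and $\delta$. By \eqref{PE} we can fix $\eta$
so small that
$$4\Pp(u)+\eta\big(1+\nu\|u\|_{p+1}^{p+1}\big)
\leq(4-8\eta)\Pp(u)+\eta\big(1+8|\E(f)|\big)\leq-\delta .$$
Set $Y_R(t)=\int_0^tW_R(u(\tau))\,d\tau$. This is a nondecreasing $C^1$
function of $t$. We have $|M_R(f)|\leq CR$ by Lemma \ref{Mbound}. So Lemma
\ref{virineq} and \eqref{MW} give, for all $R>0$ and $t\geq0$,
\begin{equation}\label{ODE}
Y_R(t)+\delta t\leq C_0\big(RY_R'(t)+1+R+(R^{-1}+R^{-\beta})t\big).
\end{equation}

Choose $R_0$ with $C_0(R_0^{-1}+R_0^{-\beta})\leq\delta/2$, and put
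$y_j=Y_{2^{-j}R_0}$ for $j\geq0$. By \eqref{ODE},
$C_0R_0y_0'(t)\geq\delta t/2-C_0(1+R_0)$. Hence
\begin{equation}\label{superlin}
y_0(t)/t\to\infty\quad\hbox{as }t\to\infty .
\end{equation}
Moreover $y_{j+1}\geq y_j$. By \eqref{ODE}, there is $C_1$ independent of $j$
such that
\begin{equation}\label{ODEj}
y_j(t)\leq C_1\big(2^{-j}y_j'(t)+2^{j\beta}(1+t)\big).
\end{equation}
Let $\tau_j=2^{1-j}C_1\beta\ln2$ and $\tau=\sum_{j\geq0}\tau_j<\infty$. By
\eqref{superlin} there is $t_0$ such that
$$y_0(t_0)\geq b:=2C_1(1+t_0+\tau).$$
Define $t_{j+1}=t_j+\tau_j$, so that $t_j\leq t_0+\tau$ for all $j$.

We claim that $y_j(t_j)\geq2^{j\beta}b$ for every $j$. Suppose that this holds
for some $j$. On $[t_j,t_{j+1}]$ we then have
$C_12^{j\beta}(1+t)\leq\frac12y_j(t)$. So \eqref{ODEj} gives
$y_j'\geq2^{j-1}y_j/C_1$ on this interval. Therefore
$$y_{j+1}(t_{j+1})\geq y_j(t_{j+1})\geq2^\beta y_j(t_j)\geq2^{(j+1)\beta}b ,$$
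which proves the claim. On the other hand, \eqref{total} gives
$$y_j(t_j)\leq\int_0^{t_0+\tau}\|u(t)\|_{\dot H^{1/2}}^2dt<\infty$$
for all $j$. This is a contradiction. \qed

\section{Stability and instability of solitary waves}

\subsection{Stability for sNLS}

We prove Corollary \ref{stab}. Theorem 0.2 of \cite{BGV} states its conclusion
for data $f\in H^1_{rad}$, under the following hypothesis: every maximal
$H^1_{rad}$ solution that is bounded in $H^{1/2}$ is global. This hypothesis
holds by Theorem \ref{main}.

Now let $f\in H^{1/2}_{rad}$ with
${\rm dist}_{H^{1/2}}(f,\mathcal B_r)<\delta$. For large $N$ the datum $P_Nf$
satisfies the same inequality. So its solution is global and stays within
distance $\epsilon$ of $\mathcal B_r$. By continuous dependence, $u(t)$ stays
within distance $\epsilon$ of $\mathcal B_r$ on $(-T_-,T_+)$. In particular it
is bounded in $H^{1/2}$, and so it is global. \qed

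\subsection{The Dichotomy for HW}

We prove Corollary \ref{dich}. Let $p=1+\frac2n$. Then $\E(Q)=0$, and the sharp
Gagliardo--Nirenberg inequality (see \cite{FLS}) reads
$$\E(u)\geq\frac12\Big(1-\big(\|u\|_2/\|Q\|_2\big)^{2/n}\Big)
\|u\|_{\dot H^{1/2}}^2 .$$
So Theorem \ref{main} gives global existence when $\|f\|_2<\|Q\|_2$. For
$\lambda>1$ we have $\E(\lambda Q)<0$, and Theorem \ref{blow} applies.

Let $p>1+\frac2n$ and $\E(f)<\mathcal I_r$. By the conservation laws,
$\Pp(u(t))$ never vanishes, so its sign is constant. If it is positive, then
$$\E(f)\geq\E(u)-\frac{2\Pp(u)}{n(p-1)}
=\Big(\frac12-\frac1{n(p-1)}\Big)\|u\|_{\dot H^{1/2}}^2 ,$$
and the solution is global.

For the remaining claims, let $v\neq0$ and
$v_\lambda=\lambda^{n/2}v(\lambda\,\cdot)$. This scaling preserves the mass.
The function
$$g(\lambda)=\E(v_\lambda)=\frac\lambda2\|v\|_{\dot H^{1/2}}^2
-\frac{\lambda^{n(p-1)/2}}{p+1}\|v\|_{p+1}^{p+1}$$
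is strictly concave, $g'(0)>0$, and $\Pp(v_\lambda)=\lambda g'(\lambda)$.

Take $v=u(t)$ with $\Pp(v)<0$. Then $g'(\lambda_0)=0$ for some
$\lambda_0\in(0,1)$, and
$$\mathcal I_r\leq g(\lambda_0)\leq g(1)+(\lambda_0-1)g'(1)
\leq\E(f)-\Pp(u(t)).$$
Hence $\Pp(u(t))\leq\E(f)-\mathcal I_r<0$ for all $t$, and Theorem \ref{blow}
applies.

Finally, let $v$ be a radial minimizer for $\mathcal I_r$. Then $g'(1)=0$. So
$\E(v_\lambda)<\mathcal I_r$ and $\Pp(v_\lambda)<0$ for every $\lambda>1$, and
$v_\lambda\to v$ in $H^{1/2}$ as $\lambda\to1$. \qed

\section{Appendix}

We show that the uniform lifespan in Theorem \ref{main} is lost at the energy
critical power.

\begin{prop}
Let $n\geq2$, $m=0$, $\mu=1$ and $p=1+\frac2{n-1}$. Let $f\in H^1_{rad}$ with
$\E(f)<0$. The data $f_\lambda=\lambda^{\frac{n-1}2}f(\lambda\,\cdot)$,
$\lambda\geq1$, are bounded in $H^{1/2}$. There are no $T,K>0$ such that every
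$f_\lambda$ has a solution in $C([0,T];H^1_{rad})$ with $H^{1/2}$ norm at most
$K$.
\end{prop}

\begin{proof}
We still have $H^1\subset L^{2p}$ and $p\leq3$. So \eqref{GN}, Lemmas
\ref{transfer} and \ref{Mbound}, Proposition \ref{virial}, \eqref{PE} and
\eqref{raw} remain valid, with $a=1$.

The scaling preserves the $\dot H^{1/2}$ norm and decreases the mass. Suppose
that $T$ and $K$ exist, and undo the scaling. For each $\lambda$ we get a
solution $u$ on $[0,\lambda T]$ with datum $f$. Its mass is $\|f\|_2^2$, and
$\|u(t)\|_{\dot H^{1/2}}\leq K$. With constants independent of $\lambda$ and
$R$, we then have $|M_R(u)|\leq CR$ and
$$\int\omega_R|u|^{p+1}dx\leq
C\sum_\rho\omega_R(\rho)\rho^{-1}\ell_\rho k_\rho^{\frac{p-1}2}\leq\frac CR .$$
By \eqref{PE} and \eqref{raw}, we can fix $R$ such that
$\frac d{dt}M_R(u)\leq\E(f)<0$. Thus $\lambda T|\E(f)|\leq CR$, which is false
for large $\lambda$.
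\end{proof}

\end{document}
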